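# Perturbation theory to all orders for the nonlinear Schrödinger equation with Bernoulli and other singular random potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** An expansion in the strength $\beta$ of the nonlinearity is constructed for the nonlinear Schrödinger equation on a disordered one-dimensional lattice. The hopping is arbitrary, and the single-site law is any non-degenerate law of bounded support, including the Bernoulli law. An almost sure lower bound on all the small denominators is proved. It is used to show that the series is asymptotic, and that the wave packet stays exponentially localized, up to times $\exp(|\ln|\beta||^{p})$ for every $p<6/5$. No conjecture is used.

## 1. Introduction

The subject of this paper is the fate of a localized wave packet under the nonlinear Schrödinger equation (NLSE)

$$
i\partial_t\psi=-J[\psi(x+1)+\psi(x-1)]+\varepsilon_x\psi+\beta|\psi|^2\psi,\qquad x\in\mathbb Z. \tag{1.1}
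$$

The $\varepsilon_x$ are independent with a common law $\mu$. We assume only that the support of $\mu$ is compact and contains at least two points. In particular, the potential may take just two values. The hopping $J\ne0$ is arbitrary.

Equation (1.1) models light in disordered waveguide arrays and condensates in random lattices. For $\beta=0$ all states are exponentially localized, for every such $\mu$ [3, 4]. For $\beta\ne0$ published simulations show slow spreading [5]. Let $\gamma>0$ be the minimum of the Lyapunov exponent over the spectrum, and suppose that

$$
|\psi(x,0)|\le Ae^{-\nu_0|x|},\qquad 0<\nu<\min(\nu_0,\gamma). \tag{1.2}
$$

The question is for how long $|\psi(x,t)|\le Ce^{-\nu|x|}$, and for how long perturbation theory describes $\psi$. An eigenstate of the linear problem satisfies (1.2) with any $\nu_0<\gamma$.

Most rigorous results concern the atomic limit, in which $\epsilon=|J|+|\beta|$ is small. There Wang and Zhang [6] controlled the tail of the packet for times $\epsilon^{-N}$, for any $N$. Cong, Shi and Zhang [7] reached $\exp(c\ln^2\epsilon/\ln|\ln\epsilon|)$, and Mi, Sun, Wang and Zhao [8] bounded the second moment on that time scale. Special quasi-periodic solutions were constructed in [9], and at arbitrary disorder in [10]. De Roeck, Huveneers and Prośniak [11] treated the Klein–Gordon chain at fixed coupling, by a method which does not carry over directly to (1.1).

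At fixed $J$, Fishman, Krivolapov and Soffer [2] obtained localization of an initial eigenstate for times $O(\beta^{-2})$. The long-time problem in this regime is listed as open in [8]. In [1] the same authors developed an expansion to any order $N$. They bounded its remainder by a multiple of $t|\beta|^Ne^{CN^2}e^{-\nu|x|}$ for $t=O(\beta^{-1})$, which confines the packet behind a logarithmic front. That bound rests on conjectures about the eigenvalues, the basic one being that they have a bounded joint density.

All these nonlinear results assume that $\mu$ has a density. A Bernoulli potential offers no continuous parameter with which to avoid resonances, and at strong disorder even its density of states is not absolutely continuous [3]. The closest earlier denominator estimate known to us is Bourgain's bound on differences of two eigenvalues in a box [12].

Here we prove that for almost every potential, all sufficiently small $\beta\neq0$, all data (1.2) and all $N\ge1$,

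$$
\Big|\psi(x,t)-\sum_{j<N}\beta^j\psi^{(j)}(x,t)\Big|\le|\beta|^Ne^{CN^6\ln^4(N+1)}e^{-\nu|x|} \tag{1.3}
$$

throughout the time interval

$$
|t|\le T_\beta=\exp\Big(\frac{c\,|\ln|\beta||^{6/5}}{(\ln|\ln|\beta||)^{4/5}}\Big). \tag{1.4}
$$

The terms $\psi^{(j)}$ are almost periodic in time and exponentially localized. In comparison with [1], the conjectures and the density are dropped, the time exceeds every power of $1/|\beta|$, and the error does not grow with $t$. The dependence on $N$ is worse than in the conditional bound of [1].

The expansion is set up in Section 2, and its secular terms are removed in Section 3. Section 4 contains the main new step, a lower bound on all integer combinations of eigenvalues. The general term is estimated in Section 5 and the remainder in Section 6. Those two sections adapt the standard normal form method (see [13, 14]). Section 7 gives a summary and open problems.

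## 2. Setting up the perturbation theory

We rescale time so that $J=1$. In Section 4 and the Appendix, the constants $C,c>0$ depend only on $\mu$. Elsewhere they may also depend on the realization $\omega$ of the potential and on $A,\nu_0,\nu$.

### 2.1. The linear problem

Let $H$ be the linear part of (1.1) and $H_I$ its restriction to a finite interval $I$. All their spectra lie in $\Sigma=[\min\operatorname{supp}\mu-2,\max\operatorname{supp}\mu+2]$. Put $\Delta_I=\det(H_I-E)$, $\Delta_\emptyset=1$, and

$$
T(v,E)=\begin{pmatrix}v-E&-1\\1&0\end{pmatrix}.
$$

For $I=[a,b]$ we use the vector

$$
X_I(E)=T(\varepsilon_a,E)\cdots T(\varepsilon_b,E)e_1=(\Delta_{[a,b]},\Delta_{[a+1,b]}).
$$

The Green function $G_I=(H_I-E)^{-1}$ satisfies

$$
G_I(x,y)=\Delta_{[a,x-1]}\Delta_{[y+1,b]}/\Delta_I,\qquad x\le y. \tag{2.1}
$$

Two known results are needed. The first is the large deviation bound ([3]; see also [15, §2.1]). For all $E\in\Sigma$, all unit vectors $v$ and all $n\ge1$,

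$$
\Pr\big(\|T(\varepsilon_1,E)\cdots T(\varepsilon_n,E)v\|\le e^{cn}\big)\le Ce^{-cn}. \tag{2.2}
$$

The second is localization [4, §6]. Almost surely $H$ has a real orthonormal eigenbasis $u_n$, with eigenvalues $E_n$ and centers $x_n$, such that for every $0<\eta<\gamma$,

$$
|u_n(x)|\le C_{\omega,\eta}\,e^{\eta|x_n|}e^{-(\gamma-\eta)|x-x_n|}. \tag{2.3}
$$

This implies $\#\{n:|x_n|\le L\}\le C(1+L)$ [16]. Hence, for $0<b'<\min(b,\gamma)$, the triangle inequality gives

$$
\sum_x|u_n(x)|e^{-b|x|}\le Ce^{-b'|x_n|},\qquad \sum_n|u_n(x)|e^{-b|x_n|}\le Ce^{-b'|x|}. \tag{2.4}
$$

### 2.2. The equation for the coefficients

Writing $\psi=\sum_nc_n(t)u_n$ turns (1.1) into

$$
i\dot c_n=E_nc_n+\beta F_n(c,c,c),\qquad F_n(c,c',c'')=\sum_{m_1,m_2,m_3}V_n^{m_1m_2m_3}\,\bar c_{m_1}c'_{m_2}c''_{m_3}, \tag{2.5}
$$

where $V_n^{m_1m_2m_3}=\sum_xu_nu_{m_1}u_{m_2}u_{m_3}$. Fix $\nu_1$ with $\nu<\nu_1<\min(\nu_0,\gamma)$, and set

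$$
\|c\|_*=\sup_ne^{\nu_1|x_n|}|c_n|.
$$

By (2.4), $\|c(0)\|_*\le C$ and $|\psi(x)|\le C\|c\|_*e^{-\nu|x|}$.

Choose $\sigma>0$ with $\nu_1+\sigma<\min(\gamma,3\nu_1-6\sigma)$. The two inequalities (2.4) show that the nonlinearity improves decay:

$$
\sum_{m_1,m_2,m_3}|V_n^{m_1m_2m_3}|\prod_{i=1}^3e^{-(\nu_1-\sigma)|x_{m_i}|}\le C_Fe^{-(\nu_1+\sigma)|x_n|}. \tag{2.6}
$$

## 3. Removal of the secular terms

A polynomial *of order* $j$ will mean a map with components

$$
P_n(z)=\sum_{|p|=j+1,\ |q|=j}P_{n,p,q}\,z^p\bar z^q
$$

and real coefficients. We look for polynomials $U_j,Z_j$ of order $j$, with $U_0(z)=z$, such that (2.5) is solved by

$$
c=\sum_{j\ge0}\beta^jU_j(z),\qquad i\dot z_n=E_nz_n+\sum_{j\ge1}\beta^jZ_{j,n}(z). \tag{3.1}
$$

Let $\mathcal D_Z=\sum_m(Z_m\partial_{z_m}-\bar Z_m\partial_{\bar z_m})$. This is $i\,d/dt$ along the flow $i\dot z=Z(z)$. Comparison of the terms of order $\beta^j$ gives

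$$
(k\cdot E)\,U_{j,n,p,q}+Z_{j,n,p,q}=R_{j,n,p,q},\qquad k=p-q-e_n, \tag{3.2}
$$

where $k\cdot E=\sum_mk_mE_m$ and

$$
R_j=\sum_{j_1+j_2+j_3=j-1}F(U_{j_1},U_{j_2},U_{j_3})-\sum_{i=1}^{j-1}\mathcal D_{Z_i}U_{j-i}. \tag{3.3}
$$

**Proposition 1.** *Suppose that $k\cdot E\ne0$ for $k\ne0$, and that the sums over modes in (3.3) converge absolutely. Then (3.2) has a solution with*

$$
Z_{j,n}(z)=E_n^{(j)}(z)\,z_n,
$$

*where $E_n^{(j)}$ is real and depends only on the numbers $|z_m|^2$.*

*Proof.* By induction, $R_j$ is a polynomial of order $j$. A monomial of $R_j$ with $k\ne0$ is divided by $k\cdot E$ and assigned to $U_j$. A monomial with $k=0$ is assigned to $Z_j$. It is a real multiple of $z_n\prod_m|z_m|^{2q_m}$. ∎

Both hypotheses are verified below. At any finite order, the second equation in (3.1) preserves every $|z_n|$. It therefore only renormalizes the energies, and no secular term appears. For example, at $z=e_0$,

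$$
E_n^{(1)}=(2-\delta_{n0})V_n^{n00},\qquad U_{1,n}=\frac{V_n^{000}}{E_0-E_n}\quad(n\ne0),
$$

in agreement with [1]. Unlike [1], we keep the renormalized energies only in the phases, so that all denominators belong to the linear problem.

## 4. The small denominator problem

Given finitely many eigenfunctions, we cut the lattice to the right of all of them. The potential beyond the cut shifts each eigenvalue by a multiple of a Green function. We show that a linear combination of Green functions at different energies is unlikely to be close to any prescribed number.

In this section norms are Euclidean, and $\hat v=v/\|v\|$.

### 4.1. Two energies

For $E,E'\in\Sigma$ put $g_x=T(\varepsilon_x,E)\otimes T(\varepsilon_x,E')$. The following algebraic fact is proved in the Appendix.

**Lemma 2.** *There are $\kappa,q>0$ such that for all $E,E'\in\Sigma$ and all unit vectors $\ell,w\in\mathbb R^2\otimes\mathbb R^2$,*

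$$
\Pr\big(|\langle\ell,g_1\cdots g_9w\rangle|\ge\kappa|E-E'|^q\big)\ge\kappa.
$$

It leads to a version of Guivarc'h's regularity theorem for random matrix products (see [17]), with explicit dependence on $E-E'$.

**Lemma 3.** *Let $\lambda\ge1$, $|E-E'|\ge e^{-\lambda}$ and $0\le s\le n$. Put $X=X_{[1,n]}(E)$ and $X'=X_{[1,n]}(E')$. For every unit vector $\ell$,*

$$
\Pr\big(|\langle\ell,\hat X\otimes\hat X'\rangle|\le e^{-s}\big)\le Ce^{-cs/\lambda}. \tag{4.1}
$$

*Proof.* We may suppose that $s/\lambda$ is large. Let $b=\lceil C_0\lambda\rceil$, with $C_0$ large, and let $c_0$ be small. Starting at site 1, form $K=\lfloor c_0s/(b+9)\rfloor$ consecutive blocks. Each has a head of 9 sites followed by a body of $b$ sites. For the $j$th block write

$$
X\otimes X'=P_jh_jS_jY_j.
$$

Here $P_j,h_j,S_j$ are the products of the $g_x$ before the block, over its head, and over its body. The vector $Y_j$ is the product of the remaining matrices applied to $\mathbf e=e_1\otimes e_1$. Consider two properties of the block:

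$$
\text{(a)}\ \ \big|\langle\widehat{P_j^T\ell},\,h_j\widehat{S_j\mathbf e}\rangle\big|\ge\kappa e^{-q\lambda},\qquad
\text{(b)}\ \ \min_\pm\big\|\widehat{S_jY_j}\pm\widehat{S_j\mathbf e}\big\|\le Ce^{-cb}.
$$

By Lemma 2, (a) has probability at least $\kappa$ given the earlier blocks.

For (b), note that $Y_j$ is a tensor product of two vectors. At each energy the transfer matrix of the body has determinant one. If it stretches two unit vectors by $e^{cb}$, the sine of the angle between their images is at most $e^{-2cb}$. By (2.2), given the later sites, (b) therefore fails with probability at most $Ce^{-cb}\le\kappa/4$.

Apply Azuma's inequality to (a) from left to right, and to (b) from right to left. Outside an event of probability $2e^{-cK}$, some block has both properties. For that block,

$$
|\langle\ell,X\otimes X'\rangle|\ge\tfrac\kappa2e^{-q\lambda}\|P_j^T\ell\|\,\|S_jY_j\|\ge\tfrac\kappa2e^{-q\lambda}C^{-c_0s}\|X\otimes X'\|.
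$$

The right side exceeds $e^{-s}\|X\otimes X'\|$. ∎

Taking $|E-E'|=1$ and a product vector $\ell$, we obtain for every unit $\ell\in\mathbb R^2$

$$
\Pr\big(|\langle\ell,\hat X\rangle|\le e^{-s}\big)\le Ce^{-cs},\qquad 0\le s\le n. \tag{4.2}
$$

The same bounds hold with the interval reflected.

Inequality (4.2) implies the following spacing bound. For the Bernoulli law this is essentially [12, Proposition 6]. A short proof for general $\mu$ is given in the Appendix.

**Corollary 4.** *If $I$ has $n$ sites and $0\le s\le n$, the probability that two eigenvalues of $H_I$ lie within $e^{-s}$ of each other is at most $Cn^5e^{-cs}$.*

### 4.2. Sums of products of independent factors

A direct treatment of $r$ energies would take place in dimension $2^r$. The next lemma allows us to pass from two energies to $r$ at a polynomial cost.

**Lemma 5.** *Let $r\ge2$, $p=\lceil\ln r\rceil+2$, $D=pr^2$ and $0<\eta\le1/2$. Let $\chi_{n,i}$ be real numbers, for $1\le n\le r'\le r$ and $1\le i\le D$, such that*

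$$
|\chi_{n,i}|\le1/\eta,\qquad|\chi_{n,i}-\chi_{n',i}|\ge\eta\quad(n\ne n').
$$

*Let $\xi$ be uniform on $\{0,1\}^D$, and put $b_n(\xi)=b_n\prod_i\chi_{n,i}^{\xi_i}$ with arbitrary real $b_n$. Then*

$$
\Pr\Big(\Big|\sum_nb_n(\xi)\Big|\ge\eta^{5r}\max_n|b_n(\xi)|\Big)\ge\frac1{8r}. \tag{4.3}
$$

*Proof.* Split the $D$ indices into $r$ groups of size $pr$. Choose one index $i_n$ uniformly from each group, independently, and let $S=\{i_1,\dots,i_r\}$. For $\pi\in\{0,1\}^S$, let $Y^\pi\in\mathbb R^{r'}$ have entries $\prod_{i\in S}\chi_{m,i}^{\pi_i}$.

Fix $n$ and consider the vector whose $m$th entry is

$$
\prod_{n'\le r',\ n'\ne n}\big(\chi_{m,i_{n'}}-\chi_{n',i_{n'}}\big).
$$

It is a multiple of $e_n$, of length at least $\eta^{r}$. It is also a combination of the $Y^\pi$ with coefficients of total modulus at most $(2/\eta)^{r}$. In particular the $Y^\pi$ span $\mathbb R^{r'}$, a fact familiar from Kruskal-rank arguments for tensors.

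Choose patterns $\pi^1,\dots,\pi^{r'}$, depending only on $S$, which maximize $|\det(Y^{\pi^1},\dots,Y^{\pi^{r'}})|$. By Cramer's rule, each $Y^\pi$ is a combination of these vectors with coefficients in $[-1,1]$. Hence, for all $a\in\mathbb R^{r'}$,

$$
\max_l|\langle a,Y^{\pi^l}\rangle|\ge r^{-1}(\eta^2/2)^r\max_n|a_n|\ge\eta^{4r}\max_n|a_n|. \tag{4.4}
$$

Let $\mathcal G$ be the event in (4.3), and let $\xi^l$ be $\xi$ overwritten on $S$ by $\pi^l$. Apply (4.4) to $a_n=b_n\prod_{i\notin S}\chi_{n,i}^{\xi_i}$. Since $|b_n(\xi^l)|\le\eta^{-r}|a_n|$, at least one $\xi^l$ always lies in $\mathcal G$. Thus $\Pr(\xi^l\in\mathcal G)\ge1/r$ for some fixed $l$.

With respect to the uniform law, $\xi^l$ has the density $\varrho(\xi)=2^r\Pr_S\big(\xi|_S=\pi^l(S)\big)$. For independent copies $S_1,\dots,S_p$ of $S$,

$$
\mathbb E\varrho^p\le\mathbb E\,2^{\,pr-|S_1\cup\dots\cup S_p|}\le(1+1/r)^{pr}\le e^p.
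$$

Indeed, each of the $pr$ draws repeats an earlier one with conditional probability at most $1/r$. Hölder's inequality gives $1/r\le e\Pr(\mathcal G)^{1-1/p}$. Since $p-1\ge\ln(er)$, we conclude that $\Pr(\mathcal G)\ge1/(e^2r)$. ∎

### 4.3. Many energies

Let $\mathcal E\subset\Sigma$ be an $e^{-\lambda}$-separated set, and let $\tau_E$, $E\in\mathcal E$, be real numbers with $|\tau_E|\le e^\lambda$. Put

$$
A_E=H_{[1,R]}-E-\tau_E\delta_1\delta_1^T,\qquad m_E=A_E^{-1}(1,1).
$$

Let $\mathcal F$ be a family of at most $e^{r\lambda}$ expressions $f=a_*+\sum_Ea_Em_E$ with non-random real coefficients. In each of them, between 1 and $r$ of the $a_E$ are nonzero.

**Proposition 6.** *There are $\lambda_0,C_*>0$ and $0<c_*\le1$ with the following property. Let $\lambda\ge\lambda_0$, $2\le r\le e^\lambda$ and $R\ge Q:=C_*r^5\lambda^4$. Then, with probability at least $1-e^{-\lambda}$, for all $E\in\mathcal E$ and $f\in\mathcal F$,*

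$$
|\det A_E|\ge e^{c_*R},\qquad|m_E|\le e^Q,\qquad|f|\ge e^{-Q}\max_E|a_E|. \tag{4.5}
$$

*Proof.* We freeze most of the potential and leave a binary choice at sparse sites. This device comes from the free sites of Bourgain and Kenig [18] and the Bernoulli decomposition of [19]. Set

$$
K=\lceil C_1r^4\lambda^2\rceil,\qquad s=C_2\lambda^2,\qquad\delta=e^{-2s},\qquad B=\lceil C_3rs\rceil.
$$

The constants $C_1,C_2,C_3,C_*,\lambda_0$ are chosen large, in this order. In particular $K,r\le1/\delta$.

*Step 1: the frozen variables.* Mark the sites $1+i(B+1)$, $0\le i\le K$. Let $I_i$ be the interval of unmarked sites which follows the $i$th marked site. It has $B$ sites for $i<K$, and at least $B$ sites for $i=K$.

Realize the potential at the $i$th marked site as $v_i^{\xi_i}$, where $v_i^0,v_i^1$ have law $\mu$, $\xi_i$ is a fair coin, and all these variables are independent. Fix $0<\kappa_0<1$ with $\Pr(|v_i^0-v_i^1|\ge\kappa_0)\ge\kappa_0$. Call $i$ *active* if $|v_i^0-v_i^1|\ge\kappa_0$.

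Define $t_i(E)=1/\Delta_{I_i}(E)$ and, for $j=0,1$,

$$
d_i^j(E)=v_i^j-E-G_{I_{i-1}}(\text{last},\text{last})-G_{I_i}(\text{first},\text{first}).
$$

Here "first" and "last" denote the endpoints of the interval. For $i=0$ the first Green function is replaced by $\tau_E$.

Outside an event of probability $e^{-2\lambda}$, at least $\kappa_0K/2$ indices are active, and for all $i$, $j$ and $E\ne E'$ in $\mathcal E$,

$$
|t_i(E)|\le e^{-c|I_i|},\qquad\delta\le|d_i^j(E)|\le1/\delta, \tag{4.6}
$$

$$
|d_i^0(E)d_i^1(E')\pm d_i^1(E)d_i^0(E')|\ge\delta\qquad(i\text{ active}). \tag{4.7}
$$

To see this, condition on everything outside $I_i$ and write $X_{I_i}(E)=(X_1,X_2)$. Then $t_i=1/X_1$ and $G_{I_i}(\text{first},\text{first})=X_2/X_1$. Thus (4.6) follows from (2.2), from (4.2), and from the reflected form of (4.2) on $I_{i-1}$.

Each expression in (4.7) is affine in $X_2/X_1$ and in $X_2'/X_1'$, so it equals $\langle\ell,X\otimes X'\rangle/(X_1X_1')$ for some $\ell$. With the plus sign, one entry of $\ell$ is 2. With the minus sign, one entry is $v_i^1-v_i^0$. Hence $\|\ell\|\ge\kappa_0$, and (4.1) applies.

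There are at most $e^{7\lambda}$ conditions, each failing with probability at most $Ce^{-cC_2\lambda}$. The number of active indices is controlled by Hoeffding's inequality. This proves the claim.

Fix variables with these properties, together with the coins at the inactive indices. Only the active coins remain random.

*Step 2: elimination of the intervals.* The Schur complement of $A_E$ on the marked sites is tridiagonal. Its diagonal entries are $d_i=d_i^{\xi_i}$ and its off-diagonal entries are $-t_i$. Gaussian elimination gives

$$
m_E=\sum_{i=0}^K\frac{w_i}{p_i},\qquad\det A_E=\prod_{i=0}^K\frac{p_i}{t_i},
$$

where

$$
p_0=d_0,\qquad p_{i+1}=d_{i+1}-t_i^2/p_i,\qquad w_0=1,\qquad w_{i+1}=w_it_i^2/p_i^2.
$$

For large $C_3$ we have $t_i^2\le\delta^{100r}$. Also $|t_i|\ge C^{-B}$ for $i<K$. By induction, for every choice of the coins,

$$
p_i=d_i\big(1+O(\delta^{90r})\big),\qquad e^{-CB}\le w_{i+1}/w_i\le\delta^{90r}. \tag{4.8}
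$$

The first two bounds in (4.5) follow.

*Step 3: the effect of one coin.* Fix $f\in\mathcal F$ and write

$$
f=a_*+\sum_{i=0}^Kf_i,\qquad f_i=\sum_Ea_E\frac{w_i(E)}{p_i(E)},\qquad W_i=\max_E|a_E|w_i(E).
$$

The term $f_i$ depends only on $\xi_0,\dots,\xi_i$, and $W_i$ only on $\xi_0,\dots,\xi_{i-1}$. Let $\mathcal N_i$ be the event

$$
|a_*+f_0+\dots+f_i|\le\delta^{40r}W_i.
$$

By (4.8), $|\sum_{j>i}f_j|\le\frac12\delta^{40r}W_i$. So if even one $\mathcal N_i$ fails, then

$$
|f|\ge\tfrac12\delta^{40r}e^{-CBK}\max_E|a_E|\ge e^{-Q}\max_E|a_E|. \tag{4.9}
$$

For an active $i$, (4.8) also gives

$$
f_i\big|_{\xi_i=0}-f_i\big|_{\xi_i=1}=\sum_Eb_E(\xi)\big(1+O(\delta^{80r})\big), \tag{4.10}
$$

where

$$
b_E(\xi)=a_E\,\frac{v_i^1-v_i^0}{d_i^0d_i^1}\prod_{j<i}\Big(\frac{t_j}{d_j^{\xi_j}}\Big)^2,\qquad\max_E|b_E(\xi)|\ge\delta^3W_i.
$$

An earlier active coin $\xi_j$ enters $b_E$ through the factor $\chi_j(E)^{\xi_j}$, with $\chi_j=(d_j^0/d_j^1)^2$. By (4.6) and (4.7),

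$$
\chi_j(E)\le\delta^{-4},\qquad|\chi_j(E)-\chi_j(E')|\ge\delta^6.
$$

*Step 4: iteration.* With $D$ as in Lemma 5, arrange the active indices in consecutive groups of $D+1$. If $C_1$ is large, there are at least $48r^2\lambda$ complete groups. Let $i$ be the last index of a group, and condition on the earlier groups.

Apply Lemma 5, with $\eta=\delta^6$, to the first $D$ coins of the group. With probability at least $1/(8r)$, the difference (4.10) exceeds $2\delta^{40r}W_i$ in modulus. In that case $\mathcal N_i$ fails for at least one value of $\xi_i$. Consequently

$$
\Pr\Big(\bigcap_i\mathcal N_i\Big)\le\Big(1-\frac1{16r}\Big)^{48r^2\lambda}\le e^{-3r\lambda}.
$$

Summing over $\mathcal F$ and using (4.9) completes the proof. ∎

### 4.4. Combinations of eigenvalues

For a finitely supported integer vector $k\ne0$, put $|k|=\sum_n|k_n|$ and $L(k)=\max\{|x_n|:k_n\ne0\}$.

**Theorem 7.** *For almost every potential there is $C_\omega<\infty$ such that, for all such $k$,*

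$$
|k\cdot E|\ge\exp\big(-C_\omega|k|^5\ln^4(2+|k|+L(k))\big). \tag{4.11}
$$

*In particular, the eigenvalues are almost surely linearly independent over $\mathbb Q$.*

*Proof.* For a large integer $M$ and an integer $2\le r\le M^{1/6}$, put

$$
\lambda=C_4\ln M,\qquad Q=C_*r^5\lambda^4,\qquad R=\lceil7Q/c_*\rceil,\qquad\theta=e^{-C_5R},
$$

with $C_4,C_5$ large. Note that $\ln(1/\theta)=o(M)$.

*Step 1: the good event.* For $|y|\le M$ let $I=[-2M,y]$. Let $\mathcal E$ be the spectrum of $H_I$, with real normalized eigenvectors $\phi_E$. None of them vanishes at the endpoint $y$.

Condition on the potential in $I$. If $\mathcal E$ is $e^{-\lambda}$-separated, apply Proposition 6 on $[y+1,y+R]$ with

$$
\tau_E=\sum_{E'\ne E}\frac{\phi_{E'}(y)^2}{E'-E}
$$

and with the family

$$
f=\sum_Ek_E\big(E-\phi_E(y)^2m_E\big),\qquad k\in\mathbb Z^{\mathcal E},\quad1\le|k|\le r. \tag{4.12}
$$

This family has at most $(7M)^r\le e^{r\lambda}$ members.

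By Corollary 4 and Proposition 6, the separation and (4.5) hold for all $y$ and $r$, except with probability $M^{-2}$. By the Borel–Cantelli lemma they hold for all $M\ge M_0(\omega)$. Increasing $M_0$, we may assume by (2.3) that every $u_n$ with $|x_n|\le M/2$ has norm at most $\theta^3$ outside $[-M,M]$.

*Step 2: the left of the cut.* Let $1\le|k|\le r$ and $L(k)\le M/2$. Let $y$ be the largest site at which $|u_n(y)|>\theta$ for some $n$ with $k_n\ne0$. Then $|y|\le M$.

Fix any $n$ with $k_n\ne0$ and write $u=u_n$. We have $\|u|_I\|^2\ge1-3M\theta^2$ and

$$
(H_I-E_n)u|_I=u(y+1)\delta_y+O(\theta^3).
$$

Hence there is $E\in\mathcal E$ with $|E-E_n|\le2\theta$. The other points of $\mathcal E$ are at distance at least $e^{-\lambda}/2$ from $E_n$.

Put $\alpha=\langle\phi_E,u\rangle$ and $\phi=\phi_E(y)$. Expansion of the last equation in the basis $\phi_{E'}$ shows that $|\alpha|\ge0.9$ and

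$$
(E-E_n)\alpha=u(y+1)\phi+O(\theta^3), \tag{4.13}
$$

$$
u(y)=\alpha\phi+\tau_Eu(y+1)+O(\theta^2e^{2\lambda}). \tag{4.14}
$$

By Bessel's inequality, different $n$ give different $E$.

*Step 3: the right of the cut.* On $[y+1,y+R]$, the eigenvalue equation and (4.14) give

$$
A_Eu=\alpha\phi\,\delta_{y+1}+u(y+R+1)\delta_{y+R}+O(\theta^2e^{2\lambda}),
$$

where the error bound holds for each entry.

The last entry of $A_E^{-1}\delta_{y+1}$ is $1/\det A_E$, of modulus at most $e^{-7Q}$. Solving the recurrence backwards shows that all entries of this vector are at most $C^R$ in modulus. Taking the scalar product with it, we obtain for large $C_5$

$$
u(y+1)=\alpha\phi\,m_E+O(\theta e^{-7Q}). \tag{4.15}
$$

The eigenvalue equation at $y+1$ gives $|u(y)|\le C\theta$, so $|\phi|\le C\theta e^\lambda$ by (4.14). Substitution of (4.15) into (4.13) yields

$$
E_n=E-\phi^2m_E+O(\theta^2e^{\lambda-7Q}). \tag{4.16}
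$$

For a mode with $|u(y)|>\theta$, equations (4.14) and (4.15) give $\theta/2\le|\phi|(1+e^{\lambda+Q})$. Hence $|\phi|\ge\theta e^{-2Q}$ for that mode.

*Step 4: conclusion.* Up to the errors in (4.16), $k\cdot E$ is an expression (4.12) with $\max_E|a_E|\ge\theta^2e^{-4Q}$. By (4.5),

$$
|k\cdot E|\ge\theta^2e^{-5Q}-Cr\theta^2e^{\lambda-7Q}\ge e^{-Cr^5\ln^4M}.
$$

For an arbitrary $k$, take $r=\max(2,|k|)$ and $M=\max(M_0,2L(k),r^6)$. ∎

## 5. Estimate of the general term

From now on we fix a potential for which (2.3) and (4.11) hold. For a polynomial $P$ and $0\le s\le\sigma$, put

$$
[P]_s=\sup_ne^{(\nu_1+s)|x_n|}\sum_{p,q}|P_{n,p,q}|\exp\Big(-(\nu_1-s)\sum_m(p_m+q_m)|x_m|\Big).
$$

This norm increases with $s$.

On the ball $\|z\|_*\le1$, a polynomial of order $j$ is bounded by $[P]_0$, and its derivative by $(2j+1)[P]_0$. Similarly $|E_n^{(j)}|\le[Z_j]_0$ there. As a function of the sequence $(|z_m|)_m$, $E_n^{(j)}$ has Lipschitz constant at most $2j[Z_j]_0$.

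Taking absolute values of all coefficients and using (2.6), we find

$$
[F(P,P',P'')]_s\le C_F[P]_s[P']_s[P'']_s,\qquad[\mathcal D_ZP]_s\le(2j+1)[Z]_s[P]_s. \tag{5.1}
$$

In the first inequality, an argument equal to $U_0$ contributes the factor 1. In the second, $j$ is the order of $P$.

Fix $N$ and let $s_j=\sigma(1-j/N)$ for $0\le j\le N$. A monomial in (3.2) has $|k|\le2N+2$. Passing from $s_{j-1}$ to $s_j$ multiplies its weight by at most $e^{-\sigma L(k)/N}$. Theorem 7 therefore gives

$$
[U_j]_{s_j},\ [Z_j]_{s_j}\le\Gamma\,[R_j]_{s_{j-1}}, \tag{5.2}
$$

where

$$
\Gamma=\sup_{L\ge0}\exp\big(CN^5\ln^4(2N+4+L)-\sigma L/N\big)\le e^{C'N^5\ln^4(N+1)}.
$$

The last inequality holds because the exponent is negative once $L$ exceeds a constant times $N^{12}$.

Let $\Lambda=(C_F+2)N^2\Gamma$. Suppose that $[U_i]_{s_i}$ and $[Z_i]_{s_i}$ are at most $\Lambda^{2i-1}$ for $1\le i<j$. The first sum in (3.3) has at most $N^2$ terms, each of norm at most $C_F\Lambda^{2j-2}$. The second has at most $N$ terms, each of norm at most $2N\Lambda^{2j-2}$. By (5.2), the bound holds for $i=j$ as well. We have proved the following.

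**Theorem 8.** *Almost surely, all sums over modes in Section 3 converge absolutely. There is a constant $C$, independent of $N$, such that*

$$
[U_j]_0,\ [Z_j]_0\le\Theta_N^{\,j}\quad(1\le j\le N),\qquad\Theta_N=e^{CN^5\ln^4(N+1)}. \tag{5.3}
$$

## 6. Estimate of the remainder

Multiplying $\psi$ by a constant and dividing $\beta$ by its square preserves (1.1) and (3.1). We may therefore assume that $\|c(0)\|_*\le1/4$.

By conservation of the $\ell^2$ norm and Gronwall's inequality, the solution is global and is $C^1$ in time for the norm $\sup_xe^{\nu_0|x|}|\psi(x)|$. By (2.4), $c(t)$ is $C^1$ for the norm $\|\cdot\|_*$.

Let $|\beta|$ be small and put $\epsilon=|\beta|^{1/2}$. Let $N_*$ be the largest integer with $\Theta_{N_*}\le1/\epsilon$. Then

$$
N_*\asymp|\ln|\beta||^{1/5}(\ln|\ln|\beta||)^{-4/5}, \tag{6.1}
$$

and $|\beta|^j[U_j]_0$ and $|\beta|^j[Z_j]_0$ are at most $\epsilon^j$ for $1\le j\le N_*$. Define

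$$
\Phi=\sum_{j=0}^{N_*}\beta^jU_j,\qquad\Omega_n=E_n+\sum_{j=1}^{N_*}\beta^jE_n^{(j)}.
$$

On the unit ball, $\Phi-\mathrm{id}$ and its derivative are $O(\epsilon)$. Hence $\Phi$ has a $C^1$ inverse on the ball $\|c\|_*<3/4$, and this inverse differs from the identity by $O(\epsilon)$.

By (3.2), all terms up to order $\beta^{N_*}$ cancel in

$$
\mathcal R=E\Phi+\beta F(\Phi,\Phi,\Phi)-\mathcal D_{\Omega z}\Phi.
$$

Applying (5.1) to the remaining terms gives, on the unit ball,

$$
\|\mathcal R\|_*\le CN_*^3\epsilon^{N_*+1}\le\tfrac12\epsilon^{N_*}.
$$

As long as $\|c(t)\|_*<3/4$, the function $\zeta(t)=\Phi^{-1}(c(t))$ satisfies

$$
\dot\zeta=-i\Omega(\zeta)\zeta+\rho,\qquad\rho=-\Phi'(\zeta)^{-1}[i\mathcal R(\zeta)],\qquad\|\rho\|_*\le\epsilon^{N_*}. \tag{6.2}
$$

Put $z=\zeta(0)$ and $E_n'=\Omega_n(z)$. Since $\Omega_n$ is real,

$$
\big||\zeta_n(t)|-|z_n|\big|\le\epsilon^{N_*}|t|\,e^{-\nu_1|x_n|}. \tag{6.3}
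$$

For $|t|\le\epsilon^{-N_*/4}$ this implies $\|c(t)\|_*\le1/2$. By continuity, (6.2) holds on that whole time interval. By (6.1), the interval contains (1.4) if the constant $c$ there is small.

The Lipschitz bound on $E_n^{(j)}$ and (6.3) give $|\Omega_n(\zeta(t))-E_n'|\le\epsilon^{N_*}|t|$. Integration of (6.2) then gives $\|\zeta(t)-e^{-iE't}z\|_*\le\epsilon^{N_*}(|t|+t^2)$. Therefore

$$
\|c(t)-\Phi(e^{-iE't}z)\|_*\le4|\beta|^{N_*/4}. \tag{6.4}
$$

It remains to truncate the series at an arbitrary order $N$.

Suppose first that $4N\le N_*$. Then (6.4) is at most $4|\beta|^N$. The terms of $\Phi$ with $j\ge2N$ contribute at most $2|\beta|^N$. Those with $N\le j<2N$ contribute at most $N|\beta|^N\Theta_{2N}^{2N}$.

Suppose next that $4N>N_*$. Then $|\beta|\Theta_{4N}^2>1$. The truncation error is at most $1+N\Theta_N^N$, and hence at most $|\beta|^N\Theta_{4N}^{2N}(1+N\Theta_N^N)$.

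The same two cases apply to the series for $E_n'$. This establishes the main result.

**Theorem 9.** *Let $\mu$ have compact support containing at least two points. For almost every potential, and for all $A,\nu_0,\nu$ as in (1.2), there are $\beta_0,C,c>0$ with the following property. For $0<|\beta|\le\beta_0$ and every initial state (1.2), there are amplitudes $z$, with $\|z\|_*\le C$, and real energies $E_n'$, such that for all $N\ge1$ and $|t|\le T_\beta$,*

$$
\Big\|c(t)-\sum_{j<N}\beta^jU_j(e^{-iE't}z)\Big\|_*+\sup_n\Big|E_n'-E_n-\sum_{1\le j<N}\beta^jE_n^{(j)}(z)\Big|\le|\beta|^Ne^{CN^6\ln^4(N+1)}. \tag{6.5}
$$

*Consequently (1.3) holds with $\psi^{(j)}(x,t)=\sum_nU_{j,n}(e^{-iE't}z)\,u_n(x)$.*

The polynomials $U_j$ and $E_n^{(j)}$ depend only on the linear problem. At $t=0$, (6.5) determines $z$ from the initial state to every order in $\beta$. As in [1], the terms of the series retain a dependence on $\beta$ through renormalized quantities. By Theorem 8 they are bounded uniformly in $\beta$ and $t$.

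The case $N=1$ gives the following.

**Corollary 10.** *Under the same assumptions, for $|t|\le T_\beta$,*

$$
|\psi(x,t)|\le Ce^{-\nu|x|},\qquad\big||c_n(t)|-|c_n(0)|\big|\le C|\beta|e^{-\nu|x_n|}.
$$

*In particular, every moment of the packet is bounded on this time interval, uniformly in $\beta$.*

## 7. Summary

The perturbation series for (1.1) was shown to be asymptotic, almost surely and uniformly on the super-polynomial time scale (1.4). During this time the packet keeps a fixed exponential envelope. For an initial eigenstate, the decay rate of this envelope can be taken arbitrarily close to $\gamma$. These statements hold at any hopping and for every non-degenerate bounded single-site law. The conjectures of [1] were not proved here. They were replaced by Theorem 7, which remains valid for atomic laws.

Several questions are left open.

1. For a Bernoulli potential, does the packet remain localized for all times, with high probability when $\beta$ is small?
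2. What is the best power of $|k|$ in (4.11)? Replacing 5 by 1 would raise the exponent $6/5$ in (1.4) to 2, the value obtained in the atomic limit for uniform disorder [7, 8].
3. What is the true growth of the terms with the order?
4. Does Theorem 7 extend to Bernoulli potentials on a strip?

## Appendix

**Proof of Lemma 2.** Fix $v\ne v'$ in $\operatorname{supp}\mu$, and let $E\ne E'$. Put

$$
A=T(v,E)\otimes T(v,E'),\qquad B=T(v',E)\otimes T(v',E').
$$

We first show that $BA^{-1}$, $A^{-1}B$ and $A^{-2}BA$ have no common invariant subspace other than $0$ and $\mathbb R^4$. At either energy,

$$
T(v')T(v)^{-1}=\begin{pmatrix}1&v'-v\\0&1\end{pmatrix},\qquad T(v)^{-1}T(v')=\begin{pmatrix}1&0\\v-v'&1\end{pmatrix}.
$$

A subspace invariant under a unipotent matrix is invariant under all its real powers. A subspace invariant under $BA^{-1}$ and $A^{-1}B$ is therefore invariant under $g\otimes g$ for every $g\in SL_2(\mathbb R)$. If it is proper and nonzero, it is the space of symmetric tensors or the space of antisymmetric tensors.

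A product $U\otimes U'$ of invertible matrices preserves one of these spaces only if $U$ and $U'$ are proportional. The two factors of $A^{-2}BA$ are nontrivial unipotent matrices, whose fixed lines are spanned by $(1,v-E)$ and $(1,v-E')$. They are not proportional, and the claim follows.

Let $\mathcal W_j$ be the span of the images of $w$ under all words of length $j$ in $A$ and $B$. Then $\mathcal W_{j+1}=A\mathcal W_j+B\mathcal W_j$, so the dimensions do not decrease. If $\dim\mathcal W_j=\dim\mathcal W_{j+3}$, then $\mathcal W_{i+1}=A\mathcal W_i=B\mathcal W_i$ for $i=j,j+1,j+2$. In that case $\mathcal W_{j+1}$ is invariant under the three matrices above, and so equals $\mathbb R^4$. It follows that $\mathcal W_9=\mathbb R^4$.

The maximum of $|\langle\ell,gw\rangle|$ over the words $g$ of length 9 is a continuous semialgebraic function of $(E,E',\ell,w)$ on a compact semialgebraic set. We have shown that it can vanish only where $E=E'$. By the Łojasiewicz inequality [20, §2.6], it is at least $c|E-E'|^q$ for some $q$.

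Finally, $P=\langle\ell,g_1\cdots g_9w\rangle$ is a polynomial of degree at most two in each of $\varepsilon_1,\dots,\varepsilon_9$. The restrictions of such polynomials to $(\operatorname{supp}\mu)^9$ form a finite-dimensional space. On this space the supremum norm and the $L^2(\mu^9)$ norm are equivalent. Hence $\Pr(|P|\ge c\sup|P|)\ge c$, which proves the lemma. ∎

**Proof of Corollary 4.** Let $I=[1,n]$. Fix $E\in\Sigma$, sites $x\le y$ in $I$, and $s\le n/2$. With the convention $\Delta_{[1,-1]}=0$,

$$
\Delta_I=\langle Y,X_{[x,n]}\rangle,\qquad Y=(\Delta_{[1,x-1]},-\Delta_{[1,x-2]}).
$$

The two vectors are independent, and one of them involves at least $n/2$ sites. By (4.2) and (2.2), except with probability $Ce^{-cs}$,

$$
|\Delta_I|\ge e^{-s}\|Y\|\,\|X_{[x,n]}\|,\qquad\|X_{[x,n]}\|\ge e^{-s}\|X_{[y+1,n]}\|.
$$

The second inequality is automatic when $y-x+1\le cs$.

By (2.1), these inequalities imply $|G_I(x,y)|\le e^{2s}$. Thus $\|G_I\|\le ne^{2s}$, except with probability $Cn^2e^{-cs}$. It follows that

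$$
\Pr\big(\operatorname{dist}(E,\operatorname{spec}H_I)\le e^{-s}\big)\le Cn^3e^{-cs},\qquad0\le s\le2n. \tag{A.1}
$$

Indeed, if $e^{s/2}>n$ we apply the previous bound with $s/4$, and otherwise (A.1) is trivial.

Now suppose that $H_I$ has two eigenvalues in a closed interval $\mathcal J$ of length $e^{-s}$. By interlacing, deleting any one site leaves an eigenvalue in $\mathcal J$. In particular, $H_{[2,n]}$ has one.

Let $x$ be the largest index in $[1,n-1]$ for which $H_{[x+1,n]}$ has an eigenvalue in $\mathcal J$. Deleting the site $x+1$ shows that $H_{[1,x]}$ also has one.

For each fixed $x$ these two operators are independent. Condition on the shorter interval, and apply (A.1) to the longer one at each eigenvalue of the shorter. Summing over these eigenvalues and over $x$ gives $Cn^5e^{-cs}$. ∎
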